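# Runaway solitons and the failure of soliton resolution for perturbed massive Thirring models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that soliton resolution for the massive Thirring model does not survive small Lorentz invariant Hamiltonian perturbations. After an arbitrarily weak term of degree seven is added, there are Schwartz data whose solution is a single soliton that accelerates itself to the speed of light. Its amplitude grows like $t^{1/3}$ and its $H^n$ norm like $t^{2n/3}$. For two Thirring fields with opposite self-couplings and an arbitrarily weak cubic interaction, such solutions start from arbitrarily small data, and a Baire generic solution in $H^n(\mathbb R)$ is unbounded. The proof constructs the motion of a solitary wave of zero energy in the Borel plane. It needs no spectral stability assumption.

## 1 Introduction

The massive Thirring model (MTM) is the system
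$$
i(u_t+u_x)+v+|v|^2u=0,\qquad i(v_t-v_x)+u+|u|^2v=0 \tag{1.1}
$$
for $u,v:\mathbb R\times\mathbb R\to\mathbb C$. Candy and Lindblad [CL18] proved modified scattering for small localized data. Saalmann [Saa18] used inverse scattering to show that generic localized solutions converge, inside the light cone, to a sum of solitons with constant velocities. He, Liu and Qu [HLQ23] also treated the regions near and outside the cone. Moreover, all $H^1$ solutions of small charge stay bounded in $H^1$ [PS14].

The last three results use integrability, and one would like to know whether they also describe nearby equations. For the defocusing nonlinear Schrödinger equation, Deift and Zhou [DZ02] showed that the integrable asymptotics persist under small perturbations of high degree. We prove that the answer for the MTM is negative.

We consider two perturbations. The first is
$$
\begin{aligned}
&i(u_t+u_x)+v+\big(1+\varepsilon F'(|uv|^2)\big)|v|^2u=0,\\
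&i(v_t-v_x)+u+\big(1+\varepsilon F'(|uv|^2)\big)|u|^2v=0,
\end{aligned} \tag{1.2}
$$
where $F(s)=\sum_{m\ge2}F_ms^m$ is a real polynomial. The second is cubic and has two fields, $j=1,2$:
$$
\begin{aligned}
&i(\partial_t+\partial_x)u_j+v_j+\textstyle\sum_l g_{jl}|v_l|^2u_j=0,\\
&i(\partial_t-\partial_x)v_j+u_j+\textstyle\sum_l g_{jl}|u_l|^2v_j=0,
\end{aligned}
\qquad (g_{jl})=\begin{pmatrix}1&\beta\\ \beta&-1\end{pmatrix}. \tag{1.3}
$$
For $\beta=0$, the pairs $(u_1,v_1)$ and $(\bar u_2,-\bar v_2)$ are independent solutions of (1.1). Both (1.2) and (1.3) are Hamiltonian, Lorentz invariant and globally well-posed in $H^n$ for every integer $n\ge1$.

We write $\psi_j=(u_j,v_j)$. The Pauli matrices $\sigma_1,\sigma_3$ act on each $\psi_j$, and $\mathcal S$ is the Schwartz space.

**Definition 1.1.** Let $(e^{-i\omega_jt}\phi_j(x))_j$ be a solitary wave. A solution $\psi\in C([0,\infty);\mathcal S)$ is a *runaway soliton with profile $\phi$* if there are constants $d,\Lambda>0$ and real functions $r,q,\Theta_j$ such that $\psi(t,x)=0$ for $x\le t-d$ and
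$$
\psi_j(t,x)=e^{-i\Theta_j(t)}e^{r(t)\sigma_3/2}\Big[e^{i\omega_jz\tanh r(t)}\phi_j(z)+R_j(t,z)\Big],\qquad z=(x-q(t))\cosh r(t), \tag{1.4}
$$
where $q'=\tanh r$ and, as $t\to\infty$,
$$
e^{r(t)}\sim\Lambda t^{2/3},\qquad q(t)=t-d+O(t^{-1/3}),\qquad R_j(t,\cdot)\to0\ \text{ in }\mathcal S .
$$

The leading term in (1.4) is the solitary wave boosted to the velocity $q'(t)\to1$. For the profiles below, (1.4) gives
$$
\|\psi(t)\|_{L^\infty}\sim Ct^{1/3},\qquad \|\psi(t)\|_{H^n}\sim C_nt^{2n/3},\qquad |\psi(t,t-d+\cdot)|^2\rightharpoonup\|\phi\|_{L^2}^2\,\delta_0, \tag{1.5}
$$
with $C,C_n>0$. Such a solution is therefore not a finite sum of uniformly moving solitary waves plus a bounded remainder.

**Theorem 1.2.** *Assume that*
$$
\mathfrak m(F):=8\pi\sum_{m\ge2}F_m\frac{(m-1)^2}{2m-1}\binom{4m-4}{2m-2}<0,
$$
*for example $F(s)=-s^2$. For every sufficiently small $\varepsilon>0$, equation (1.2) has a solitary wave $e^{-i\omega t}\phi$ such that each neighborhood of $\phi$ in $\mathcal S$ contains the initial datum of a runaway soliton with profile $\phi$.*

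Thus, for every $F$ outside a hyperplane, one of the two signs of $\varepsilon$ destroys soliton resolution. For the cubic system the failure is generic.

**Theorem 1.3.** *There is $\beta_0>0$ such that the following holds for (1.3) whenever $0<|\beta|<\beta_0$ and $n\ge1$.*

(i) *There are runaway solitons with initial data of arbitrarily small $H^n$ norm.*

(ii) *For all initial data in a dense $G_\delta$ subset of $H^n(\mathbb R;\mathbb C^4)$ and all $\alpha<1/3$,*
$$
\limsup_{t\to\infty}t^{-\alpha}\|\psi(t)\|_{L^\infty}=\limsup_{t\to\infty}t^{-2n\alpha}\|\psi(t)\|_{H^n}=\infty .
$$

Three comments describe the scope of these results.

1. Every solution satisfies $\|\psi(t)\|_{L^\infty}=O(t^{1/2})$, see Lemma 2.1. At $\beta=0$ small solutions are bounded, by [PS14].
2. A runaway soliton eventually vanishes in each cone $|x|\le ct$ with $c<1$. What fails is resolution on the whole line.
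3. Genericity in Theorem 1.3 refers to unweighted spaces. We do not claim it in weighted spaces, or for (1.2).

Both theorems come from solitary waves of zero energy, that is, of zero inertial mass. Berkolaiko, Comech and Sukhtayev [BCS15] showed that vanishing energy enlarges a Jordan block of the linearized operator. They found such waves numerically in Thirring models with power nonlinearities, and connected the resulting instability with acceleration. The self-acceleration of a pair of opposite masses goes back to Bondi [Bon57]. For pulses it has been studied numerically and by approximate methods in [BP13, SM19]. Curvature corrections to the motion of a relativistic kink were derived formally in [KPP97]. We know of no earlier construction of an exact self-accelerating solution of finite charge for a nonlinear Dirac equation.

Our proof uses the Borel–Laplace method, see [Cos09]. It also uses the idea of correcting an exponentially accurate approximate solution from infinite time, as in [Mer90, CLC11]. Baire's theorem was applied to the growth of Sobolev norms in [Han14, GG17].

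Section 2 collects the Hamiltonian formalism. Section 3 states a general criterion, Theorem 3.1, and outlines its proof, which occupies Sections 4–7. Theorems 1.2 and 1.3 are deduced in Section 8. One computation is left to the appendix.

## 2 Solitary waves of zero energy

Let $\psi=(\psi_1,\dots,\psi_N)\in\mathbb C^{2N}$. We also write $\psi_j$ for the vector whose other fields are replaced by zero. Let $G$ be a real polynomial in the products $|u_j|^2|v_l|^2$, without constant term and invariant under $u\leftrightarrow v$. Put $\mathcal N=\partial G/\partial\bar\psi$. Both (1.2) and (1.3) have the form
$$
i\psi_t+i\sigma_3\psi_x+\sigma_1\psi+\mathcal N(\psi)=0 . \tag{2.1}
$$
The next lemma follows the argument of [Del78], see also [Pel11].

**Lemma 2.1.** *Equation (2.1) defines a continuous global flow on $H^n$, $n\ge1$, with propagation speed one, and*
$$\|\psi(t)\|_{L^\infty}\le C\big(\|\psi(0)\|_{L^\infty}+|t|^{1/2}\|\psi(0)\|_{L^2}\big).$$

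*Proof.* Local well-posedness, finite propagation speed and continuation as long as $\psi$ is bounded are standard. The nonlinearity multiplies each component by a real function. Hence $|(\partial_t+\partial_x)|u_j||\le|v_j|$ and
$$\partial_t(|u_j|^2+|v_j|^2)+\partial_x(|u_j|^2-|v_j|^2)=0.$$
The conservation law gives $2\int|v_j(t,x+t)|^2dt\le\|\psi(0)\|_{L^2}^2$. Cauchy–Schwarz now bounds $u_j$, and $v_j$ is treated in the same way. ∎

### 2.1 Conserved quantities and symmetries

Gradients refer to $\langle f,g\rangle=\operatorname{Re}\int f^\dagger g$. The energy density is
$$\mathsf e(\psi)=-\tfrac12\big[\operatorname{Re}\psi^\dagger(i\sigma_3\psi_x+\sigma_1\psi)+G(\psi)\big].$$
We set
$$
E=\int\mathsf e\,dx,\qquad K=\int x\,\mathsf e\,dx,\qquad P=\tfrac12\langle\psi,-i\psi_x\rangle,\qquad Q_j=\tfrac12\|\psi_j\|_{L^2}^2 .
$$
Then (2.1) reads $i\psi_t=E'(\psi)$, and $K'=xE'-\frac i2\sigma_3\psi$. If $\psi\in C^1$ and $\psi_x$ decay exponentially, then
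$$
\begin{gathered}
\langle E',iK'\rangle=P,\qquad \langle P',iK'\rangle=-\langle\psi_x,K'\rangle=E,\qquad \langle P',iE'\rangle=0,\\
\langle Q_j',iA'\rangle=0\quad\text{for }A=E,K,P,Q_l .
\end{gathered} \tag{2.2}
$$
For the first identity, note that $\langle E',iK'\rangle=\frac12\langle E',\sigma_3\psi\rangle$, and that the terms of $\mathsf e$ without derivatives are invariant under $\psi\mapsto e^{r\sigma_3}\psi$. The others follow by differentiating along translations and phase rotations.

Given signs $\iota_j=\pm1$, define
$$
(\mathcal T\psi)_j=-(\bar v_j,\bar u_j),\qquad (\mathcal R\psi)_j(x)=\iota_j\overline{\psi_j(-x)} .
$$
These commuting isometric involutions anticommute with $i$. The map $\mathcal T$ preserves $E,K,Q_j$ and reverses the sign of $P$. The map $\mathcal R$ preserves $E,P,Q_j$ and reverses the sign of $K$.

### 2.2 The linearized operator

Let $|\omega_j|<1$ and $S=E-\sum\omega_jQ_j$. A *symmetric wave* is a function $\phi\in H^1$ with $S'(\phi)=0$, all $\phi_j\ne0$, and $\mathcal T\phi=\mathcal R\phi=\phi$ for some choice of signs. In particular $\phi_j=(U_j,-\bar U_j)$.

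Fix $a>0$ with $3a<\min_j(1-\omega_j^2)^{1/2}$. By the stationary equation, $\phi$ and its derivatives are $O(e^{-3a|x|})$. The operator $L=S''(\phi)$ is self-adjoint and Fredholm, and it commutes with $\mathcal T$ and $\mathcal R$. Its kernel contains $\phi'$ and all $i\phi_j$. We write $L^{-1}$ for its inverse on $(\ker L)^\perp$.

Differentiating the boosted waves in the rapidity shows that $\frac12\sigma_3\phi+ix\sum\omega_j\phi_j-t\phi'$ solves $ih_t=Lh$. This function equals $iK'(\phi)-t\phi'$. Therefore, as in [BCS15],
$$
L\big(iK'(\phi)\big)=-i\phi'=P'(\phi). \tag{2.3}
$$

**Lemma 2.2.** (i) *The $\mathcal T$-odd part of $\ker L$ is spanned by the $i\phi_j$.*

(ii) *If $g\perp\ker L$ is continuous and $|g|\le e^{-b|x|}$ with $a\le b\le2a$, then $f=L^{-1}g$ satisfies $|f|+|f'|\le Ce^{-b|x|}$, uniformly in $b$.*

*Proof.* (i) For every $\psi$ we have $2\operatorname{Im}\psi_j^\dagger S'(\psi)=-\partial_x(|u_j|^2-|v_j|^2)$. Hence the first variations of $|u_j|^2$ and $|v_j|^2$ along $h\in\ker L$ are equal. If $\mathcal Th=-h$, they are also opposite, so they vanish. Then $h_j$ solves the same complex linear $2\times2$ system as $\phi_j$. Their Wronskian has constant modulus and tends to zero, so $h_j\in\mathbb C\phi_j$. Oddness gives $h_j\in i\mathbb R\phi_j$.

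(ii) Write $L=L_\infty-d\mathcal N(\phi)$. The kernel of $L_\infty^{-1}$ is $O(e^{-3a|x-x'|})$, and $\|f\|_{L^\infty}\le C\|f\|_{H^1}\le C$. Now use $f=L_\infty^{-1}(g+d\mathcal N(\phi)f)$ and the equation. ∎

Suppose that $E(\phi)=0$ and that $\ker L$ is spanned by $\phi'$ and the $i\phi_j$. By (2.2), $K'(\phi)\perp\ker L$, so we can define
$$
\chi=-L^{-1}K'(\phi),\qquad \mathfrak c=\langle L\chi,\chi\rangle=-\langle K'(\phi),\chi\rangle . \tag{2.4}
$$
Note that $\mathcal T\chi=\chi$ and $\mathcal R\chi=-\chi$.

**Definition 2.3.** A symmetric wave is a *nondegenerate wave of zero energy* if

- (W1) $\ker L=\operatorname{span}\{\phi',i\phi_1,\dots,i\phi_N\}$;
- (W2) the matrix $\langle\phi_j,L^{-1}\phi_l\rangle$ is invertible;
- (W3) $E(\phi)=0$ and $\mathfrak c\neq0$.

Along a smooth family of waves, the matrix in (W2) is $\partial Q_j/\partial\omega_l$.

## 3 Strategy of the proof

**Theorem 3.1.** *Let $\phi$ be a nondegenerate wave of zero energy for (2.1). Every neighborhood of $\phi$ in $\mathcal S$ contains the initial datum of a runaway soliton with profile $\phi$.*

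### 3.1 Accelerated coordinates

Put $x^\pm=t\pm x$. A timelike curve with proper time $\tau$ and rapidity $\eta(\tau)$ is given by $x^\pm=X^\pm(\tau)$, where $(X^\pm)'=e^{\pm\eta}$. Its proper acceleration is $k=\eta'$. Near the curve we set
$$
x^\pm=X^\pm(\tau)\pm ye^{\pm\eta(\tau)},\qquad \psi_j=e^{-i\theta_j(\tau)}e^{\eta(\tau)\sigma_3/2}\Phi_j(\tau,y),\qquad \theta_j'=\omega_j+\nu_j . \tag{3.1}
$$
Since $e^{\pm\eta}(\partial_t\pm\partial_x)=(1+ky)^{-1}\partial_\tau\pm\partial_y$, equation (2.1) becomes
$$
i\partial_\tau\Phi=S'(\Phi)-\sum_j\nu_j\Phi_j+kK'(\Phi). \tag{3.2}
$$

### 3.2 Summary of the proof of Theorem 3.1

The following formal calculation explains the rate. By (2.2), solutions of (3.2) satisfy $\partial_\tau(E-P)=k(E-P)$, so the condition $E=P$ is preserved. For small, slowly varying $k$ one finds
$$\Phi\approx\phi+k\chi,\qquad E-P\approx E(\phi)+\mathfrak c\big(k'+\tfrac12k^2\big).$$
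If $E(\phi)=0$, the condition $E=P$ is solved by $k=2/\tau$. Then $e^\eta\approx\tau^2$ and $t\approx\tau^3/6$. The proof has four steps.

**Step 1.** We solve (3.2) up to an exponentially small error, by solving its Borel transform exactly on a short interval (Section 4).

**Step 2.** We introduce conformal coordinates on the half-plane bounded by the light ray which the curve approaches (Section 5).

**Step 3.** We remove the error in an exponentially weighted space. The weight only has to avoid a countable set, so no stability information is needed (Section 6).

**Step 4.** We take the rest frame at a late proper time as the laboratory frame, and extend the solution by zero across the light ray (Section 7).

## 4 An exponentially accurate approximate solution

**Proposition 4.1.** *There are $h>0$ and smooth functions $k(\tau),\nu_j(\tau),\Phi(\tau,y)$, $\tau\ge1$, such that for all $m$ and all multi-indices $\alpha$,*
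$$
\partial_\tau^m\Big(k-\frac2\tau\Big)=O(\tau^{-3-m}),\qquad \partial_\tau^m\nu_j=O(\tau^{-2-m}),\qquad \partial^\alpha(\Phi-\phi)=O(\tau^{-1}e^{-a|y|}).
$$
*They satisfy (3.2) up to an error which, with each of its derivatives, is $O\big((1+|y|)e^{-a|y|-h\tau}\big)$.*

### 4.1 The equation in the Borel plane

Let $\mathbb A=C([0,1];\mathbb R)$ with the supremum norm and the product
$$(f*g)(p)=\int_0^pf(p-p')g(p')\,dp'.$$
We adjoin a unit and identify its multiples with real numbers. The operator $Df=-pf$, with $D=0$ on the unit, is a bounded derivation.

Let $\mathbb X^0$ be the space of continuous $f:[0,1]\times\mathbb R\to\mathbb C^{2N}\simeq\mathbb R^{4N}$ with finite norm $\sup e^{a(2-p)|y|}|f(p,y)|$. Let $\mathbb X^1=\{f:f,\partial_yf\in\mathbb X^0\}$. We evaluate polynomial expressions in $\Phi=\phi+f$ by multiplying pointwise in $y$ and by convolution in $p$. Here $\phi$ is a multiple of the unit. These products are bounded on $\mathbb X^0$. The dependence of the weight on $p$ absorbs the factor $y$ in $K'$: since
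$$|y|\int_0^pe^{-a(2-p')|y|}dp'\le a^{-1}e^{-a(2-p)|y|},$$
we have
$$
\|y\,k*f\|_{\mathbb X^0}\le a^{-1}\|k\|_{\mathbb A}\|f\|_{\mathbb X^0}. \tag{4.1}
$$

Given $(h,k)\in\mathbb R\times\mathbb A$, we look for $f\in\mathbb X^1$ with $f(p,\cdot)\perp\ker L$, for $\nu\in\mathbb A^N$ and for $g\in\mathbb A\otimes\ker L$ such that
$$
ihD\Phi=S'(\Phi)-\sum_j\nu_j*\Phi_j+k*K'(\Phi)+g,\qquad Q_j(\Phi)=Q_j(\phi). \tag{4.2}
$$

**Lemma 4.2.** *For small $(h,k)$, problem (4.2) has a unique small solution $(f,\nu,g)$. It is analytic in $(h,k)$ and vanishes for $k=0$. If $(E-P)(\Phi)=0$, then $g=0$.*

*Proof.* By (4.1), problem (4.2) is given by a bounded polynomial map with values in $\mathbb X^0\times\mathbb A^N$. Its linearization at the origin is
$$
(f,\nu,g)\mapsto\Big(Lf-\sum\nu_j\phi_j+g,\ (\langle\phi_j,f\rangle)_j\Big),
$$
which acts for each $p$ separately. As $\phi_j\perp\ker L$, projection onto $\ker L$ determines $g$. Then (W2) determines $\nu$, and Lemma 2.2(ii) gives $f\in\mathbb X^1$. The implicit function theorem proves the first two claims.

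The identities (2.2) are polynomial, so by polarization they remain true with coefficients in our commutative algebra. Since $D$ is a derivation, (4.2) yields
$$
hDQ_j(\Phi)=\langle i\Phi_j,g\rangle,\qquad hD(E-P)(\Phi)=k*(E-P)(\Phi)+\langle i(E-P)'(\Phi),g\rangle .
$$
If $(E-P)(\Phi)=0$, all these pairings with $g$ vanish. At $\Phi=\phi$, the vectors paired with $g$ are $i\phi_j$ and $\sum\omega_ji\phi_j-\phi'$, which form a basis of $\ker L$. The linear system for $g$ is thus a small perturbation of an invertible one, and $g=0$. ∎

### 4.2 The equation for the acceleration

Put $k=h\kappa$ with $\|\kappa\|_{\mathbb A}\le3$. Since $E(\phi)=P(\phi)=0$, we can define $\mathcal E(h,\kappa)\in\mathbb A$ by
$$
(E-P)(\Phi)=\mathfrak ch^2\big(D\kappa+\tfrac12\kappa*\kappa\big)+\mathcal E(h,\kappa). \tag{4.3}
$$

**Lemma 4.3.** *For small $h$ and $0\le p\le1$,*
$$
|\nu(p)|\le Ch^2p,\qquad |\mathcal E(h,\kappa)(p)|\le Ch^4p^3,\qquad |\mathcal E(h,\kappa)(p)-\mathcal E(h,\tilde\kappa)(p)|\le Ch^4p^3\|\kappa-\tilde\kappa\|_{\mathbb A}.
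$$

*Proof.* We first expand in $(h,k)$. By $\mathcal R$-parity, $\chi\perp\phi_j$. Hence the term of order one in $(f,\nu,g)$ is $(k\chi,0,0)$. Because the charges are fixed and $S'(\phi)=0$,
$$E(\Phi)=\tfrac12\mathfrak c\,k*k+\text{terms of order at least three}.$$

By uniqueness, $\mathcal T$ maps the solution for $(h,k)$ to the solution for $(-h,k)$. So $P(\Phi)$ is odd in $h$. Up to order two it therefore contains only the term which is linear in both $h$ and $k$. By parity, $i\chi\perp\ker L$ and $L^{-1}(i\chi)\perp\phi_j$. Hence the corresponding term of $f$ is $h(Dk)L^{-1}(i\chi)$. By (2.3),
$$
\langle P'(\phi),L^{-1}(i\chi)\rangle=\langle iK'(\phi),i\chi\rangle=-\mathfrak c .
$$
Thus $P(\Phi)=-\mathfrak c\,hDk$ up to terms of order at least three. This proves $\mathcal E=O(h^3)$.

Next, $\mathcal R$ maps the solution for $(h,k)$ to the solution for $(-h,-k)$, without changing $\nu$, $E$ or $P$. So $\nu$ and $\mathcal E$ are even in $h$ for fixed $\kappa$. Taylor's formula gives the three bounds without the powers of $p$.

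To gain these powers, let $0<\lambda\le1$ and $(\Sigma_\lambda f)(p)=\lambda f(\lambda p)$. This is an algebra homomorphism which does not increase the norms of $\mathbb A$ and $\mathbb X^1$, and $\Sigma_\lambda D=\lambda D\Sigma_\lambda$. By uniqueness, it maps the solution for $(h,\kappa)$ to the solution for $(\lambda h,\kappa(\lambda\,\cdot))$. The explicit term in (4.3) transforms in the same way. Evaluating at $p=1$, we get
$$
\lambda\,\mathcal E(h,\kappa)(\lambda)=\mathcal E(\lambda h,\kappa(\lambda\,\cdot))(1),
$$
and likewise for $\nu$. It remains to apply the previous bounds to the right-hand side. ∎

*Proof of Proposition 4.1.* Write $\kappa(p)=2+\kappa_1(p)$. By (4.3), the condition $(E-P)(\Phi)=0$ becomes
$$
\kappa_1(p)=\frac2p\int_0^p\kappa_1+\frac{(\kappa_1*\kappa_1)(p)}{2p}+\frac{\mathcal E(h,2+\kappa_1)(p)}{\mathfrak c\,h^2p}.
$$
We use the norm $\sup p^{-2}|\kappa_1(p)|$. The first operator on the right has norm $2/3$, and the second is a bounded quadratic map. By Lemma 4.3, the third has size and Lipschitz constant $O(h^2)$. For a small $h>0$, fixed from now on, the contraction principle gives a solution with $\kappa_1=O(p^2)$. By Lemma 4.2, equation (4.2) holds with $g=0$.

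In (4.2), the derivative $\partial_y\Phi$ is multiplied by $1+yk$. For each $y$ this element is invertible in the algebra with unit, because convolution is a Volterra operator. So (4.2) is an ordinary differential equation in $y$, and $f$ is smooth in $y$. If $\partial_y^lf\in\mathbb X^0$ for $l\le m$, then differentiating $m$ times gives $(1+yk)*\partial_y^{m+1}f\in\mathbb X^0$. By (4.1) and a Neumann series, $\partial_y^{m+1}f\in\mathbb X^0$.

Now apply the truncated Laplace transform
$$\tilde f(\tau)=\int_0^1e^{-h\tau p}f(p)\,dp,$$
sending the unit to $1$. It turns $hD$ into $\partial_\tau$. It is multiplicative up to the error
$$
\tilde f_1\tilde f_2-\widetilde{f_1*f_2}=\iint_{\substack{0\le p,p'\le1\\ p+p'>1}}e^{-h\tau(p+p')}f_1(p)f_2(p')\,dp\,dp' ,
$$
which is $O(e^{-h\tau}\sup|f_1|\sup|f_2|)$ together with its $\tau$-derivatives. Hence $\tilde k$, $\tilde\nu$ and $\phi+\tilde f$ solve (3.2) with the stated error. The other estimates follow from $k(p)=2h+O(p^2)$, $\nu(p)=O(p)$ and $\partial_y^mf=O(e^{-a|y|})$. ∎

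## 5 Conformal coordinates

With $k$ and $\nu_j$ from Proposition 4.1, define for $\tau\ge1$
$$
\eta=2\ln\tau-\int_\tau^\infty\Big(k(\tau')-\frac2{\tau'}\Big)d\tau',\qquad \theta_j=\omega_j\tau-\int_\tau^\infty\nu_j,\qquad X^+=\int_1^\tau e^{\eta},\qquad X^-=-\int_\tau^\infty e^{-\eta}.
$$
Then $e^\eta\sim\tau^2$, $X^+\sim\tau^3/3$ and $X^-\sim-1/\tau$. Extend $X^+$ and $X^-$ to increasing diffeomorphisms from $(0,\infty)$ onto $\mathbb R$ and $(-\infty,0)$, respectively, both equal to $-1/\tau$ near zero. The relations
$$
x^\pm=X^\pm(s_\pm),\qquad s_\pm=s\pm\xi,
$$
identify the half-plane $\{x^-<0\}$ with $\{|\xi|<s\}$. Put
$$
Z_j=e^{i\omega_js}\Big(\sqrt{(X^-)'(s_-)}\;u_j,\ \sqrt{(X^+)'(s_+)}\;v_j\Big),\qquad \Omega=\sqrt{(X^+)'(s_+)\,(X^-)'(s_-)} .
$$
Equation (2.1) is then equivalent to
$$
i\partial_sZ+i\sigma_3\partial_\xi Z+\omega Z+\Omega\sigma_1Z+\mathcal N_\Omega(Z)=0, \tag{5.1}
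$$
where $\omega Z=\sum\omega_jZ_j$. The term $\mathcal N_\Omega(Z)=\Omega^{3/2}\mathcal N(\Omega^{-1/2}Z)$ is polynomial in $Z$, $\bar Z$ and $\Omega^{-1}$.

We compare these coordinates with (3.1) in the sector $|y|\le2\vartheta\tau$, where $\vartheta>0$ is small and $\tau$ is large. There
$$
\int_\tau^{s_\pm}e^{\pm(\eta(\tau')-\eta(\tau))}d\tau'=\pm y .
$$
Since $\eta^{(m)}=O(\tau^{-m})$ for $m\ge1$, the ratios $s_\pm/\tau$ are smooth functions of $(\ln\tau,y/\tau)$ with bounded derivatives, and $s_\pm=\tau\pm y+O(y^2/\tau)$. The Jacobian matrix of $(\tau,y)\mapsto(s,\xi)$ is the identity plus $O(\vartheta)$. This map is therefore a diffeomorphism onto its image. Its derivatives of positive order, and those of its inverse, are bounded. In the sector we also have $\Omega=1+O(|\xi|/s)$.

Multiply $\Phi$ by a smooth cutoff in $y/\tau$ which equals one for $|y|\le\vartheta\tau$ and is supported in the sector. Let $\psi^{\rm app}$ be the resulting function (3.1), and let $Z^{\rm app}$ be its transform. For large $s$, the function $Z^{\rm app}$ is supported in $|\xi|\le3\vartheta s$. Proposition 4.1 gives
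$$
|Z^{\rm app}(s,\xi)-\phi(\xi)|\le Cs^{-1}e^{-a|\xi|/2},\qquad |\partial^\alpha Z^{\rm app}|\le C_\alpha e^{-a|\xi|/2}. \tag{5.2}
$$
Let $\mathcal F$ be the left-hand side of (5.1) at $Z^{\rm app}$. It is supported in the same region. The cutoff acts where $\Phi=O(e^{-a\vartheta\tau})$, so for some $\delta_*>0$,
$$
|\partial^\alpha\mathcal F|\le C_\alpha e^{-\delta_*s}. \tag{5.3}
$$

## 6 Analysis of the correction

Let $\rho:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For a large parameter $s_1$, put $\rho_1(s)=\rho(s-s_1)$ and define on all of $\mathbb R^2$
$$
\begin{aligned}
\tilde\Omega&=1+\rho_1\,\rho(2s^4s_+)\,\rho(2s^4s_-)\,(\Omega-1),\\
\mathcal V&=\rho_1\,d\mathcal N_{\tilde\Omega}(Z^{\rm app})+(1-\rho_1)\,d\mathcal N(\phi),\\
\mathcal L&=i\partial_s+i\sigma_3\partial_\xi+\omega+\tilde\Omega\sigma_1+\mathcal V .
\end{aligned}
$$
The functions $\tilde\Omega^{\pm1}$, $\mathcal V$ and each of their derivatives are bounded by powers of $\langle s\rangle=(1+s^2)^{1/2}$, uniformly in $\xi$ and $s_1$. As $s_1\to\infty$, we have $\mathcal V\to d\mathcal N(\phi)$ uniformly on $\mathbb R^2$, by (5.2). Also $\tilde\Omega\to1$ uniformly on each strip $|\xi|\le R$.

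### 6.1 The autonomous operator

**Lemma 6.1.** *For all $\delta>0$ outside a countable set, $\mathcal L_0=i\partial_s-L$ has a bounded inverse on $e^{-\delta s}L^2(\mathbb R^2)$.*

*Proof.* As a real system,
$$-i\mathcal L_0=\partial_s+\sigma_3\partial_\xi+B_\infty+B(\xi),$$
where $B_\infty$ is constant and skew-symmetric and $B$ decays exponentially. We complexify this system; in the rest of this proof $i$ is the new imaginary unit. After Fourier transformation in $s$, we need a uniform bound for the inverse of
$$
A_z=z+\sigma_3\partial_\xi+B_\infty+B,\qquad \operatorname{Re}z=-\delta .
$$
For $\operatorname{Re}z<0$, the operator $A_z-B$ has an inverse of norm at most $|\operatorname{Re}z|^{-1}$, and $B(A_z-B)^{-1}$ is compact. Also $A_z$ is invertible when $\operatorname{Re}z$ is very negative. By the analytic Fredholm theorem, $A_z$ is invertible in the open left half-plane outside a discrete set. Choose $\delta$ so that the line $\operatorname{Re}z=-\delta$ misses this set.

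If the inverses were unbounded on this line, there would be $z_n=-\delta+i\lambda_n$ with $|\lambda_n|\to\infty$, and $w_n$ with $\|w_n\|_{L^2}=1$ and $A_{z_n}w_n\to0$. The functions $e^{i\lambda_n\sigma_3\xi}w_n$ are then bounded in $H^1$. A subsequence converges in $L^2_{\rm loc}$ to some $w\in H^1$. By the Riemann–Lebesgue lemma,
$$
\sigma_3w'-\delta w+(B_\infty+B)^{\rm diag}w=0,
$$
where only the blocks commuting with $\sigma_3$ remain. Since $B_\infty^{\rm diag}$ is skew-symmetric and $B$ is integrable, a nonzero block of $w$ would have size comparable to $e^{\pm\delta\xi}$. So $w=0$, and $Bw_n\to0$ in $L^2$. This contradicts $\|(A_{z_n}-B)w_n\|_{L^2}\ge\delta$. ∎

Fix such a $\delta$ in $(0,\delta_*)$. Let $H^n_\gamma$ be the space of functions $w$ with $e^{\delta s-\gamma\langle s\rangle}w\in H^n(\mathbb R^2)$.

### 6.2 The full operator

**Lemma 6.2.** *There is $\gamma_0\in(0,\delta/4)$ such that the following holds for all large $s_1$ and all real-linear matrix functions $Y$ with $\|Y\|_{L^\infty}\le\gamma_0$.*

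(i) *For $0\le\gamma\le\gamma_0$ and $g\in H^0_\gamma$, the equation $(\mathcal L+Y)w=g$ has a unique solution in $H^0_\gamma$, and $\|w\|_{H^0_\gamma}\le C\|g\|_{H^0_\gamma}$.*

(ii) *If also $\nabla Y$ is bounded and $g\in H^1_\gamma$, then $w\in H^1_{\gamma'}$ for $\gamma<\gamma'\le\gamma_0$.*

(iii) *$\mathcal L^{-1}:H^3_0\to H^3_{\gamma_0/2}$ is bounded uniformly in $s_1$.*

*Proof.* Conjugation by $e^{-\gamma\langle s\rangle}$ adds to $Y$ a term of size at most $\gamma$. It therefore suffices to prove (i) for $\gamma=0$ and small $Y$.

The operator $\mathcal L_1=\mathcal L-\mathcal V$ has a unitary propagator on $L^2(d\xi)$. Duhamel's formula from $s=+\infty$ gives an inverse on $H^0_0$ of norm at most $1/\delta$. It is two-sided, because homogeneous solutions have constant $L^2(d\xi)$ norm.

Choose real functions $\zeta_0(\xi),\zeta_1(\xi)$ with $\zeta_0^2+\zeta_1^2=1$ and $|\zeta_l'|\le C/R$, supported in $|\xi|\le2R$ and $|\xi|\ge R$, respectively. Then
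$$
(\mathcal L+Y)\sum_{l=0,1}\zeta_l\mathcal L_l^{-1}\zeta_l=1+\sum_{l=0,1}\big(i\sigma_3\zeta_l'+(\mathcal L+Y-\mathcal L_l)\zeta_l\big)\mathcal L_l^{-1}\zeta_l .
$$
The multipliers in parentheses are uniformly small if we first take $R$ large, and then $s_1$ large and $Y$ small. A Neumann series gives a bounded right inverse. Applying the bounds for $\mathcal L_l^{-1}$ to $\zeta_lw$ and absorbing the same small terms gives $\|w\|\le C\|(\mathcal L+Y)w\|$. This proves (i).

For (ii), apply (i) with $\gamma'$ to difference quotients of $w$. The commutators are bounded by $C\langle s\rangle^M$ times translates of $|w|$, and multiplication by $\langle s\rangle^M$ maps $H^0_\gamma$ into $H^0_{\gamma'}$. Repeating this argument three times with $Y=0$ gives (iii). ∎

### 6.3 The nonlinear problem

**Proposition 6.3.** *For large $s_1$, there is a smooth function $w$ with $|\partial^\alpha w|\le C_\alpha e^{-\delta s/2}$ for $s\ge0$ and all $\alpha$, such that $Z^{\rm app}+w$ solves (5.1) in*
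$$
\mathcal D=\{s\ge s_1+2,\ s_\pm\ge s^{-4}\}.
$$

*Proof.* Put $\mathcal Q(w)=\mathcal N_{\tilde\Omega}(Z^{\rm app}+w)-\mathcal N_{\tilde\Omega}(Z^{\rm app})-d\mathcal N_{\tilde\Omega}(Z^{\rm app})w$. In $\mathcal D$ we have $\rho_1=1$ and $\tilde\Omega=\Omega$, so it suffices to solve
$$
\mathcal Lw=-\rho_1\big(\mathcal F+\mathcal Q(w)\big). \tag{6.1}
$$
By (5.3), $\|\rho_1\mathcal F\|_{H^3_0}\to0$ as $s_1\to\infty$. The polynomial $\mathcal Q$ vanishes to second order, and $H^3(\mathbb R^2)$ is an algebra. Hence $\rho_1\mathcal Q$ maps the unit ball of $H^3_{\gamma_0/2}$ into $H^3_0$ with Lipschitz constant $O(s_1^Me^{-(\delta-\gamma_0)s_1})$, for some $M$. By Lemma 6.2(iii) and the contraction principle, (6.1) has a solution in this ball when $s_1$ is large.

Since $H^3(\mathbb R^2)\subset C^1_b$, the matrix $Y=\rho_1d\mathcal Q(w)$ is small and has bounded gradient. Suppose that $w\in H^n_\gamma$ with $n\ge3$ and $\gamma<\gamma_0$. For $|\alpha|=n$, differentiating (6.1) gives $(\mathcal L+Y)\partial^\alpha w=g_\alpha$. Apart from derivatives of $\rho_1\mathcal F$, the terms in $g_\alpha$ and $\nabla g_\alpha$ are products of derivatives of $w$ with polynomially bounded coefficients. Each factor has order at most $n$, and the total order is at most $n+1$.

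If one factor has order $n$, the others are bounded. Otherwise all factors lie in $H^1\subset L^p$, $2\le p<\infty$, with the weight. Products of two or more factors occur only for $s\ge s_1$, where the additional weights are favorable. Thus $g_\alpha\in H^1_{\gamma'}$ for every $\gamma'>\gamma$. Lemma 6.2(ii) gives $w\in H^{n+1}_{\gamma'}$ for every $\gamma'\in(\gamma,\gamma_0)$. By induction $w\in H^n_{\gamma_0}$ for all $n$, and Sobolev embedding finishes the proof. ∎

## 7 Return to laboratory coordinates

*Proof of Theorem 3.1.* Let $\psi$ be the solution of (2.1) corresponding to $Z^{\rm app}+w$. For large $T$, we take the rest frame of the curve at $\tau=T$ as the laboratory frame. From now on,
$$
t\pm x=e^{\mp\eta(T)}\big(x^\pm-X^\pm(T)\big),
$$
and $\psi_j,\psi_j^{\rm app}$ are multiplied by $e^{i\omega_jT}e^{-\eta(T)\sigma_3/2}$. These operations are symmetries of (2.1). The half-plane $\{x^-<0\}$ becomes $\{x>t-d\}$, where $d=-e^{\eta(T)}X^-(T)>0$.

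*The correction.* Let $\mathcal D_T=\{t\ge0,\ x>t-d\}$. On this set at least one of $s_\pm$ is at least $T$, so $s\ge T/2$. The inequalities $t\ge0$ and $x^-<0$ also give
$$
x^+\ge-CT^3,\qquad x^-\ge-C(1+s_+^3).
$$
Hence $s_\pm\ge cs^{-3}$, and $\mathcal D_T\subset\mathcal D$ for large $T$.

On $\mathcal D_T$ we have $t\le Cs^3$. Moreover, $|x|$, the factors relating $\psi$ to $Z$, their derivatives, and each derivative of $(s,\xi)$ with respect to $(t,x)$ are bounded by powers of $s$, uniformly in $T$. Proposition 6.3 therefore gives, for all $m$ and $\alpha$,
$$
(1+t+|x|)^m\,|\partial_{t,x}^\alpha(\psi-\psi^{\rm app})|\le C_{m,\alpha}e^{-\delta s/4}\le C_{m,\alpha}e^{-c(T+t^{1/3})}\quad\text{on }\mathcal D_T. \tag{7.1}
$$
Near any point of the ray $x=t-d$ we have $\psi^{\rm app}=0$, and $s\to\infty$ as the ray is approached. By (7.1), the extension of $\psi$ by zero is a smooth solution on $\{t\ge0\}$. It belongs to $C([0,\infty);\mathcal S)$.

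*The main term.* Let $\tau_*\ge T$, and let $(t',x')$ be the rest frame of the curve at $\tau_*$. Consider a line $(t',x')=(bz,z)$ with $|b|\le1$. On this line,
$$
(b\pm1)z=\int_{\tau_*}^{s_\pm}e^{\pm(\eta(\tau')-\eta(\tau_*))}d\tau' . \tag{7.2}
$$
In this frame, and without the constant phase $e^{i\omega_jT}$, the approximate solution is
$$
\operatorname{diag}\big(e^{(\eta(s_-)-\eta(\tau_*))/2},\,e^{(\eta(\tau_*)-\eta(s_+))/2}\big)\,e^{-i\omega_js}Z_j^{\rm app}(s,\xi). \tag{7.3}
$$
By (7.2), $\tau_*$ lies between $s_-$ and $s_+$. On the support of $Z^{\rm app}$, the numbers $s_\pm$ are therefore comparable to $\tau_*$, the number $|\xi|$ is comparable to $|z|$, and all $z$-derivatives of $s_\pm$ are bounded.

By (5.2), every $z$-derivative of (7.3) is $O(e^{-c|z|})$, uniformly in $b$ and $\tau_*$. As $\tau_*\to\infty$, we have $\xi\to z$ and $s-\tau_*-bz\to0$, locally uniformly in $z$. Consequently (7.3) equals
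$$
e^{-i\omega_j\tau_*}\big[e^{-i\omega_jbz}\phi_j(z)+o(1)\big]\quad\text{in }\mathcal S,\ \text{uniformly in }b. \tag{7.4}
$$

Take first $\tau_*=T$ and $b=0$. Then (7.1) and (7.4) show that $\psi(0,\cdot)\to\phi$ in $\mathcal S$ as $T\to\infty$.

Now fix $T$. At laboratory time $t$, let $\tau(t)$, $q(t)$ and $r(t)=\eta(\tau(t))-\eta(T)$ be the proper time, position and rapidity of the curve. Then
$$t\sim\tfrac16e^{-\eta(T)}\tau^3,\qquad e^r\sim e^{-\eta(T)}\tau^2,\qquad t-q=d+e^{\eta(T)}X^-(\tau).$$
These are the required asymptotics of $r$ and $q$. The slice of constant $t$ is the line above with $\tau_*=\tau(t)$, $b=-\tanh r$ and $z=(x-q)\cosh r$. So (7.4) gives (1.4) with $\Theta_j=\omega_j(\tau(t)-T)$. The correction (7.1) is absorbed in $R_j$, since the rescaling costs only powers of $t$. ∎

## 8 Failure of soliton resolution

It remains to find nondegenerate waves of zero energy. On the $\mathcal T$-even subspace, where $\psi_j=(U_j,-\bar U_j)$, we have
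$$
\mathsf e=\sum_j\big(\operatorname{Im}\bar U_jU_j'+\operatorname{Re}U_j^2\big)-\tfrac12G,\qquad Q_j=\int|U_j|^2\,dy . \tag{8.1}
$$
A critical point of the restriction of $S$ to this subspace is a critical point of $S$. At such a point, the variation of $K$ along $(\dot U_j,-\overline{\dot U_j})_j$ is
$$
\dot K=\sum_j\int\big(2\omega_jy\operatorname{Re}\bar U_j\dot U_j-\operatorname{Im}\bar U_j\dot U_j\big)dy . \tag{8.2}
$$
By Lemma 2.2(i), condition (W1) only has to be checked on this subspace.

### 8.1 Proof of Theorem 1.2

Here $N=1$ and $G=|uv|^2+\varepsilon F(|uv|^2)$. Write
$$U=\sqrt\varrho\,e^{i\theta},\qquad V(\varrho)=\frac\varrho2+\varepsilon\frac{F(\varrho^2)}{2\varrho},\qquad \mu=\sqrt{1-\omega^2}.$$
Then $\mathsf e=\varrho(\theta'+\cos2\theta-V)$, and the stationary equation is
$$
\theta'=\omega-\cos2\theta+V+\varrho V',\qquad \varrho'=-2\varrho\sin2\theta . \tag{8.3}
$$
For small $\varepsilon$ we have $V'>1/4$ on $[0,5]$. The inverse $\Gamma=V^{-1}$ satisfies
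$$\Gamma(s)=2s-\varepsilon\frac{F(4s^2)}{2s}+O(\varepsilon^2)\quad\text{in }C^2([0,2]).$$
For $|\omega|<1$, system (8.3) has the homoclinic solution
$$
\varrho=\Gamma(\cos2\theta-\omega),\qquad \theta'=\varrho V'(\varrho)>0,\qquad \theta(0)=0 .
$$
The function $\varrho$ is even. The function $\theta$ is odd and tends to $\theta_0=\frac12\arccos\omega$ as $y\to\infty$. This is a symmetric wave, and along it $\mathsf e=\varrho(\theta'+\omega)$. On the $\mathcal T$-even subspace, $Lh=0$ is a planar linear Hamiltonian system. Its decaying solutions form a space of dimension at most one, so (W1) holds.

Using $\theta$ as the variable of integration, we get
$$
Q=\int_{-\theta_0}^{\theta_0}\Gamma'(\cos2\theta-\omega)\,d\theta,\qquad E=\int_{-\theta_0}^{\theta_0}(\Gamma+\omega\Gamma')(\cos2\theta-\omega)\,d\theta=2\mu+O(\varepsilon),
$$
uniformly in $\omega$. The integral for $E$ is continuous up to $\omega=-1$. There we use $\int_{-\pi/2}^{\pi/2}(4\cos^2\theta)^ld\theta=\pi\binom{2l}l$. With $l=2m-1$, the monomial $F_ms^m$ contributes
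$$
-\varepsilon\pi F_m\left[\binom{2l}{l}-2l\binom{2l-2}{l-1}\right]=2\pi\varepsilon F_m\frac{(l-1)^2}{l}\binom{2l-2}{l-1}
$$
at first order. Thus $E|_{\omega=-1}=\varepsilon\,\mathfrak m(F)+O(\varepsilon^2)<0$, while $E|_{\omega=0}>0$.

Fix a zero $\omega\in(-1,0)$ of $E$. It satisfies $\mu=O(\varepsilon)$. Since $dQ/d\omega=-2/\mu+O(\varepsilon)$, condition (W2) holds.

To prove $\mathfrak c\ne0$, put
$$
J(y)=\frac1{\varrho(y)}\int_y^\infty\mathsf e,\qquad J_\infty=\frac\omega{2\mu},\qquad W=\frac{\omega y+J}{V'(\varrho)},\qquad \varkappa=2V'(\varrho)+\varrho V''(\varrho).
$$
The appendix shows that
$$
\frac{\mathfrak c}2=-\frac{\omega^2}{4\mu^3}+\int_0^\infty\Big[\varkappa W^2-2\omega yW-4J_\infty(\omega y+J_\infty)\Big]dy . \tag{8.4}
$$
We claim that, for small $\varepsilon$ and with $C$ independent of $\varepsilon$,
$$
J_\infty\le J\le\pi/2,\qquad \varrho\le Ce^{-2\mu y}\qquad(y\ge0). \tag{8.5}
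$$
Since $\varrho$ decreases for $y\ge0$ and $\omega<0$, we have $J\le\int_y^\infty\theta'\le\pi/2$. Next, define $y_*$ by $\theta(y_*)=\pi/4$.

- On $[y_*,\infty)$ we have $\sin2\theta\ge\mu$, hence $\varrho'\le-2\mu\varrho$. Therefore $J\ge\omega\varrho^{-1}\int_y^\infty\varrho\ge J_\infty$.
- On $[0,y_*]$ we have $\varrho\ge\Gamma(-\omega)\ge1$ and $\theta'\ge1/4$. Therefore $y_*\le\pi$ and $J\ge-Q\ge-C\ge J_\infty$.

This proves (8.5).

Now $\varkappa=1+O(\varepsilon\varrho^2)$ and $1/V'=2+O(\varepsilon\varrho^2)$. So the integrand in (8.4) equals
$$
4(J-J_\infty)(\omega y+J+J_\infty)+O\big(\varepsilon\varrho^2(y^2+J^2)\big).
$$
By (8.5), the first term is nonpositive and the second has integral $O(\varepsilon\mu^{-3})$. Hence
$$\mathfrak c\le-\big(\tfrac12\omega^2-C\varepsilon\big)\mu^{-3}<0.$$
Theorem 3.1 applies. ∎

### 8.2 Proof of Theorem 1.3

Here $G=\sum g_{jl}|u_j|^2|v_l|^2$. We bind a small soliton of positive energy to one of negative energy. For small $\mu>0$ and real functions $A_j,B_j$ of $z=\mu y$, set
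$$
U_1=\mu(A_1+i\mu B_1),\qquad U_2=\mu(\mu B_2+iA_2),\qquad \omega_1=1-\mu^2a_1,\qquad \omega_2=-1+\mu^2a_2 .
$$
Put $N_j=A_j^2+\mu^2B_j^2$. Then (8.1) gives
$$
\mu^{-3}S=\mathsf s_1-\mathsf s_2-\beta\int N_1N_2\,dz,\qquad \mathsf s_j=\int\big(A_jB_j'-B_jA_j'+a_jN_j-2B_j^2-\tfrac12N_j^2\big)dz . \tag{8.6}
$$
This functional is smooth up to $\mu=0$. We choose $\iota_1=1$ and $\iota_2=-1$. Then $\mathcal R$-even means that the $A_j$ are even and the $B_j$ are odd.

*Existence and (W2).* At $\beta=\mu=0$, the Euler–Lagrange equations are $B_j=-A_j'/2$ and $A_j''=2a_jA_j-2A_j^3$. They are solved by $A_j=\sqrt{2a_j}\operatorname{sech}(\sqrt{2a_j}\,z)$. The kernel of the Hessian is spanned by the two translation modes
$$
e_1=(A_1',B_1',0,0),\qquad e_2=(0,0,A_2',B_2'),
$$
which are $\mathcal R$-odd.

Apply the implicit function theorem in the $\mathcal R$-even part of $H^1$ with weight $e^{|z|/2}$. It gives a smooth family of critical points for $(\beta,\mu,a_1,a_2)$ near $(0,0,\frac12,\frac12)$, whose Hessians have no $\mathcal R$-even kernel. Along this family,
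$$
\mu^{-1}Q_j=\int N_j,\qquad \mu^{-1}E=\mu^{-1}\Big(S+\sum\omega_jQ_j\Big)=\int N_1-\int N_2+O(\mu^2),
$$
and these expressions are smooth up to $\mu=0$. At $\beta=\mu=0$ we have $\int N_j=2\sqrt{2a_j}$. So (W2) holds. Moreover, with $a_1=\frac12$ we can solve $E=0$ for $a_2=a_2(\beta,\mu)$. We fix this choice.

*Condition (W1).* Let $\mathsf H$ be the Hessian of (8.6) on the $\mathcal R$-odd subspace, and define $e_1,e_2$ from the perturbed wave. Translation invariance gives $\mathsf H(e_1+e_2)=0$. The off-diagonal blocks of $\mathsf H$ come only from the last term of (8.6). It follows that $\mathsf He_1=O(\beta)$ and
$$
\langle\mathsf He_1,e_1\rangle=-\langle\mathsf He_2,e_1\rangle=\beta\int N_1'N_2'\,dz .
$$
The integral is close to $\int\big((\operatorname{sech}^2z)'\big)^2dz>0$. By continuity, the compression of $\mathsf H$ to $\{e_1,e_2\}^\perp$ is invertible, uniformly for small $(\beta,\mu)$. Its Schur complement in the direction $e_1$ is
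$$
\varsigma=\beta\int N_1'N_2'\,dz+O(\beta^2).
$$
This is nonzero for $0<|\beta|<\beta_0$ and $0<\mu<\mu_0$, where $\beta_0,\mu_0$ are absolute constants. Hence $\ker\mathsf H=\mathbb R(e_1+e_2)$, which proves (W1).

*Condition (W3).* Let $\ell$ be the functional (8.2) in the scaled variables. It equals $\sum_j\omega_j\int z\dot N_j\,dz+O(\mu^2)$ and is uniformly bounded on $L^2$. As $(\beta,\mu)\to0$,
$$\ell(e_1)\to\int z(\operatorname{sech}^2z)'\,dz=-2.$$
The Schur complement formula gives
$$
\mu^3\mathfrak c=\langle\mathsf H^{-1}\ell,\ell\rangle=\frac{\big(\ell(e_1)+O(\beta)\big)^2}{\varsigma}+O(1).
$$
Since $\varsigma=O(\beta)$, this is nonzero after decreasing $\beta_0$ and $\mu_0$.

For fixed $\beta$, Theorem 3.1 thus applies for all small $\mu$. As $\|\phi\|_{H^n}=O(\mu^{1/2})$, part (i) follows.

*Part (ii).* For $0<\alpha<1/3$ and $M\in\mathbb N$, let $\mathcal O_{\alpha,M}\subset H^n$ be the set of data such that $\|\psi(t)\|_{L^\infty}>t^\alpha$ for some $t>M$. By Lemma 2.1, this set is open.

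To see that it is dense, take a smooth datum supported in $[-R,R]$. Its solution vanishes for $x>t+R$, $t\ge0$. By (i) and a translation, there is a runaway soliton with arbitrarily small $H^n$ datum which vanishes for $x<t+R+1$. The two supports are disjoint for all $t\ge0$, so the sum of the two solutions is a solution. By (1.5), its datum lies in $\mathcal O_{\alpha,M}$.

By Baire's theorem, the intersection of the sets $\mathcal O_{\alpha,M}$ over rational $\alpha$ and all $M$ is a dense $G_\delta$. On this set the claim for $L^\infty$ holds. The claim for $H^n$ follows from conservation of charge and the inequality $\|\psi\|_{L^\infty}^{2n}\le C\|\psi\|_{L^2}^{2n-1}\|\psi\|_{H^n}$. ∎

## Appendix: Proof of (8.4)

Let $\varrho_1$ and $\theta_1$ be the variations of $\varrho$ and $\theta$ along $\chi$. Since $\mathcal R\chi=-\chi$, the function $\varrho_1$ is odd and $\theta_1$ is even. Both $\varrho_1$ and $\varrho\theta_1$ decay exponentially. Since $E=0$, the functions $J$ and $W$ are odd.

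The equation $L\chi=-K'(\phi)$ is the linearization at $k=0$ of the Euler–Lagrange equation of $\int\big((1+ky)\mathsf e-\omega\varrho\big)dy$. It reads
$$
\theta_1'=2\theta_1\sin2\theta+\varkappa\varrho_1-\omega y,\qquad \varrho_1'=-2\varrho_1\sin2\theta-4\varrho\theta_1\cos2\theta-\varrho . \tag{A.1}
$$
By (2.4) and (8.2),
$$\mathfrak c=\int(\varrho\theta_1-\omega y\varrho_1)\,dy.$$

From (8.3) and (A.1) we obtain $(\theta'\varrho_1-\varrho'\theta_1)'=(\omega y\varrho)'-\mathsf e$. Integrating from $+\infty$ gives
$$\theta'\varrho_1-\varrho'\theta_1=\varrho(\omega y+J)=\theta'W.$$
Put $\mathsf a=\theta_1/\theta'$. Then $\varrho_1=W+\mathsf a\varrho'$, and the first equation of (A.1) becomes $\mathsf a'\theta'=\varkappa W-\omega y$. Therefore
$$
\varrho\theta_1-\omega y\varrho_1=-\mathsf a\,(\theta'W)'-\omega yW=-(\theta_1W)'+\varkappa W^2-2\omega yW .
$$
By parity,
$$
\frac{\mathfrak c}2=\lim_{Y\to\infty}\left[\int_0^Y(\varkappa W^2-2\omega yW)\,dy-\theta_1(Y)W(Y)\right]. \tag{A.2}
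$$

As $y\to\infty$, we have $\varrho=Ce^{-2\mu y}(1+O(e^{-2\mu y}))$. By (A.1), also $(\varrho\theta_1)'=\varrho(\varkappa\varrho_1-\omega y)$. Hence, up to exponentially small errors,
$$
J=J_\infty,\qquad W=2(\omega y+J_\infty),\qquad \theta_1=\frac{\omega y+J_\infty}{2\mu}.
$$
It follows that
$$
\theta_1(Y)W(Y)=\frac{(\omega Y+J_\infty)^2}{\mu}+o(1)=\frac{\omega^2}{4\mu^3}+\int_0^Y4J_\infty(\omega y+J_\infty)\,dy+o(1).
$$
Substituting this into (A.2) gives (8.4). ∎
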